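\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ev}{{\rm\bf E}}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{From the Ginibre ensemble to Gaussian analytic zeros:\\ a $\beta$-ensemble in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $\beta>0$ we introduce a Hessenberg matrix with independent entries whose eigenvalues converge to an isometry-invariant point process in the plane. At $\beta=2$ this is the Ginibre process. As $\beta\to\infty$ it becomes the zero set of the planar Gaussian analytic function. For every finite $\beta$ it has the Gaussian free field fluctuations of the Coulomb gas at inverse temperature $\beta$. We describe the edge of the spectrum by a linear stochastic equation, and prove that the bulk and edge limits are universal among Hessenberg matrices with independent entries.
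\end{abstract}

\section{Introduction}

The {\bf infinite Ginibre ensemble} and the zeros of the {\bf planar Gaussian analytic function} (GAF) $\sum a_kz^k/\sqrt{k!}$ are the two basic repulsive point processes in the plane. Both are invariant under all isometries, and both repel quadratically at short range. At long range they differ. For smooth compactly supported $\varphi$, the statistic $\sum\varphi(z/R)$ has limiting variance $\frac1{4\pi}\|\nabla\varphi\|^2$ for the first \cite{RV}, and variance of order $R^{-2}$ for the second \cite{ST}.

Krishnapur and Vir\'ag \cite{KV} found a link between them. They put the Ginibre matrix in Hessenberg form and showed that its characteristic polynomials follow a P\'olya urn. It follows that the Ginibre points are the zeros of a GAF with a random covariance kernel. Their reduction is the non-Hermitian version of the tridiagonal form. On the real line, that form led to a matrix model at every temperature \cite{DE}, and then to scaling limits given by stochastic operators \cite{ES,RRV,VV}.

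We carry out such a program in the plane. It turns out that the Ginibre ensemble and the GAF zeros belong to a single family, in which the GAF zeros are the state of zero temperature.

For $\beta>0$ let
$$
H_n=\begin{pmatrix}
h_{11}&b_1&&0\\
h_{21}&h_{22}&\ddots&\\
\vdots&&\ddots&b_{n-1}\\
h_{n1}&\cdots&\cdots&h_{nn}
\end{pmatrix},\qquad Q_n(z)=\det(z-H_n).
$$
All entries are independent, $h_{kj}$ is centered complex Gaussian with $\ev|h_{kj}|^2=2/\beta$, and $b_k$ has the law of $\chi_{\beta k}/\sqrt\beta$. For $\beta=2$ this is the Hessenberg form of the Ginibre matrix. The $h_{kj}$ are complex for every $\beta$, so $\beta=1$ is not the real Ginibre matrix.

\begin{theorem}\label{t:limit}
For every $\beta>0$ there are positive random variables $A_n$ such that $Q_n/A_n$ converges in law to a random entire function $Q$, which is a GAF conditionally on a random kernel $K$. The zero set $\Z_\beta$ of $Q$ has intensity $1/\pi$, and its law is invariant under all isometries of the plane.

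The law of $\Z_\beta$ is continuous in $\beta$, and $\Z_2$ is the infinite Ginibre ensemble. As $\beta\to\infty$, the kernel $K(z,w)$ tends to $e^{z\bar w}$ and $\Z_\beta$ tends to the zero set of the planar GAF.
\end{theorem}

Translation invariance cannot be seen in $H_n$, whose recursion singles out the origin. It comes from an exact symmetry of a companion model on the sphere.

\medskip
{\bf The parameter is an inverse temperature.} This shows both at finite $n$ and in the limit.

\begin{theorem}\label{t:density}
The eigenvalues of $H_n$ have joint density proportional to
$$
W_\beta(z_1,\dots,z_n)\prod_{i<j}|z_i-z_j|^\beta\prod_i e^{-\beta|z_i|^2/2}.
$$
The factor $W_\beta$ depends only on the differences $z_i-z_j$, and tends to $1$ as $\min_{i\ne j}|z_i-z_j|\to\infty$.
\end{theorem}

\begin{theorem}\label{t:clt}
For every $\beta>0$ and every real $\varphi\in C_c^\infty(\mathbb C)$, as $R\to\infty$,
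$$
\sum_{z\in\Z_\beta}\varphi(z/R)-\frac{R^2}\pi\int\varphi\ \Rightarrow\ N\Big(0,\frac1{2\pi\beta}\|\nabla\varphi\|^2\Big).
$$
\end{theorem}

This is the variance of the two-dimensional Coulomb gas \cite{LS,BBNY}. It accounts for the difference between the two classical examples: the $\|\nabla\varphi\|^2$ term is thermal, and it vanishes at $\beta=\infty$.

\begin{corollary}
The laws of the $\Z_\beta$ are distinct. Each $\Z_\beta$ is number rigid: the points outside a disk determine the number of points inside.
\end{corollary}

The second claim follows by the argument of \cite{GP}. Apply Theorem \ref{t:clt} to functions that equal $1$ near the origin and have arbitrarily small $\|\nabla\varphi\|$.

\medskip
{\bf A stochastic operator, and universality.} Let $\mathcal W$ be complex white noise on $\mathbb R^2$. For $T>0$ and $\zeta\in\mathbb C$, set $F^T_t(\zeta)=e^{2\zeta t-t^2}$ for $t\le-T$. For $t\ge-T$ solve the linear equation
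\begin{equation}\label{sde}
dF_t(\zeta)=2(\zeta-t)F_t(\zeta)\,dt+\sqrt{8/\beta}\int_{s<t}F_s(\zeta)\,\mathcal W(ds,dt).
\end{equation}
Picard iteration gives a unique solution, entire in $\zeta$. Formally, \eqref{sde} is the eigenvalue equation of the annihilation operator $\frac12\partial_t+t$ perturbed by a triangular white noise kernel. The zeros of $F_0$ are the eigenvalues on the negative half-line with a Dirichlet condition.

By {\bf general entries} we mean the following. The $h_{kj}$ are independent, with $\ev h_{kj}=\ev h_{kj}^2=0$, $\ev|h_{kj}|^2=2/\beta$, and $\sup_{k,j}\ev|h_{kj}|^p<\infty$ for all $p$. The $b_k$ are either as above or equal to $\sqrt k$.

\begin{theorem}\label{t:univ}
As $T\to\infty$, $F_0^T/F_0^T(0)$ converges in law to a random entire function $F$. For general entries the following hold.
\begin{enumerate}
\item[(a)] $(1+\zeta/\sqrt n)^{-n}\,Q_n(\sqrt n+\zeta)/Q_n(\sqrt n)$ converges in law to $F(\zeta)$.
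\item[(b)] If $|z_n|\to\infty$ and $\sqrt n-|z_n|\to\infty$, then the eigenvalues of $H_n-z_n$ converge in law to $\Z_\beta$.
\end{enumerate}
\end{theorem}

Full matrices with independent complex entries have Ginibre bulk statistics \cite{MO,DY}. Hessenberg matrices instead have a continuum of universality classes, indexed by the variance of the entries. Section 3.3 of \cite{KV} sketches that such matrices give some mixture of GAFs near the origin. Part (b) identifies the limit in the rest of the bulk. To our knowledge, \eqref{sde} is new even for the Ginibre ensemble.

\medskip
{\bf Earlier work.} At $\beta=2$, the convergence in Theorem \ref{t:limit} is the main result of \cite{KV}, and Theorem \ref{t:clt} follows from \cite{RV}. Changing the parameters of the $\chi$ variables is the idea of \cite{DE}; see \cite{Ch} for triangular matrices. Other non-Hermitian $\beta$-models are the truncations of \cite{KK} and the tridiagonal matrices of \cite{MT}. The latter also have a Coulomb density with an extra factor, but they do not reduce to Ginibre at $\beta=2$. Our spherical model deforms the matrix pencil of \cite{Kr}. Splitting a recursion at its turning point is standard for Jacobi matrices \cite{LP,ABZ}.

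Our model is not the exact Coulomb gas when $\beta\ne2$. For $n=2$ one has $W_\beta=\ev(1+b_1^2/|z_1-z_2|^2)^{\beta/2-1}$, which for $\beta>1$ makes the short-range repulsion quadratic. The infinite-volume limit of the exact gas was recently constructed for $\beta\le2$ in \cite{BL}, and we do not claim that it equals $\Z_\beta$.

\medskip
\noindent{\bf Notation.} We write $\theta=\beta/2$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Analytic functions converge locally uniformly. Times such as $(r\pm T)^2$ are rounded to integers.

\section{The recursion and the spherical model}

As in \cite{KV}, we solve the eigenvalue equation one row at a time. Set $X_1=1$ and
\begin{equation}\label{rec}
b_kX_{k+1}(z)=zX_k(z)-\sum_{j\le k}h_{kj}X_j(z).
\end{equation}
Then $Q_n=b_1\cdots b_nX_{n+1}$. Put
$$R_k(z,w)=X_k(z)\overline{X_k(w)},\qquad S_k=R_1+\dots+R_k.$$
Let $\F_k$ be generated by the first $k-1$ rows, and write $\ev_k=\ev[\,\cdot\,|\F_k]$. In the Gaussian model $\theta b_k^2\sim\mathrm{Gamma}(\theta k)$. For both choices of $b_k$ we have $\|b_k-\sqrt k\|_p\le C_p$, and for large $k$,
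$$
\|b_k^{-1}-k^{-1/2}\|_4\le C/k,\qquad \ev b_k^{-q}=k^{-q/2}(1+O(1/k))\quad(q=1,2,4).
$$

\begin{proof}[Proof of Theorem \ref{t:density}]
Let $G$ have independent complex Gaussian entries of variance $1/\theta$, and let $v$ be an independent standard complex Gaussian vector. Set $\kappa=\det[v,Gv,\dots,G^{n-1}v]$. By \cite[Section 2]{KV}, in a suitable orthonormal basis ending with $v/|v|$, the matrix $G$ has the form of $H_n$, except that $\theta b_k^2\sim\mathrm{Gamma}(k)$. In this basis $|\kappa|=|v|^n\prod b_k^k$. Reweighting by $|\kappa|^{\beta-2}$ therefore produces exactly $H_n$.

Now use a Schur basis instead. Before reweighting, the diagonal $(z_i)$ has density proportional to $\prod|z_i-z_j|^2\prod e^{-\theta|z_i|^2}$, and the entries $t_{ij}$ above it are independent Gaussians. The left eigenvectors form a unipotent matrix $(\ell_{ij})$, where
$$\ell_{ij}=\sum_{i\le k<j}\ell_{ik}t_{kj}/(z_i-z_j)\qquad(j>i).$$
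Diagonalizing gives $|\kappa|=\prod_{i<j}|z_i-z_j|\,\prod_i|(\ell v)_i|$. This is the stated density, with
$$W_\beta=\Gamma(\theta)^{-n}\,\ev\prod_i|(\ell v)_i|^{\beta-2}.$$
As the points separate, $\ell$ tends to the identity with all moments. For $\beta\ge2$ this gives $W_\beta\to1$. For $\beta<2$, integrating $v_1,v_2,\dots$ in turn gives $W_\beta\le1$, and Fatou's lemma gives the limit.
\end{proof}

We turn to the sphere. Let $A,B$ be $(n-1)\times n$ matrices with independent complex Gaussian entries of variance $1/\theta$. The signed maximal minors of $A-zB/\sqrt n$ form a vector $P(z)$ of $n$ polynomials of degree less than $n$. Let $\mathcal R$ be the determinant of their coefficients, and reweight the law of $(A,B)$ by $|\mathcal R|^{\beta-2}$. We regard $\tilde S_n(z,w)=\langle P(z),P(w)\rangle$ as a kernel up to a positive factor.

\begin{lemma}\label{l:sphere}
For $a\in\mathbb C$ and $\psi(z)=(z+a)/(1-\bar az/n)$, the kernel
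$$(1-\bar az/n)^{n-1}(1-a\bar w/n)^{n-1}\,\tilde S_n(\psi(z),\psi(w))$$
has the law of $\tilde S_n$. This is also the law of the kernel $S_n$ built from $X_1=1$ and
\begin{equation}\label{srec}
b_kX_{k+1}=zd_kX_k-\sum_{j\le k}h_{kj}X_j+\frac z{\sqrt n}\sum_{j<k}h'_{kj}X_j .
\end{equation}
Here $h'$ is a copy of $h$, $\theta nd_k^2\sim\mathrm{Gamma}(\theta(n-k)+1)$, and all the variables are independent.
\end{lemma}

\begin{proof}
The group $SU(2)$ acts on the pair $(A,B)$ and preserves the Gaussian law. It acts on the coefficients of $P$ through a representation of determinant one, so it preserves $\mathcal R$ as well. The element proportional to $(A,B)\mapsto(A-aB/\sqrt n,\,B+\bar aA/\sqrt n)$ gives the first claim.

Unitary row and column operations change neither $\tilde S_n$ nor $|\mathcal R|$. We apply them before reweighting. Column operations bring $B$ to the form $(B_0,0)$. Here $B_0$ is lower triangular with independent entries, Gaussian below the diagonal, and its diagonal entries $\sqrt nd_k$ satisfy $\theta nd_k^2\sim\mathrm{Gamma}(n-k+1)$.

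Choose a unitary $U$, depending only on the last column of $A$, that maps this column to a positive multiple $b_{n-1}$ of the last basis vector. Write $UB_0=B_0'V$, with $V$ unitary and $B_0'$ lower triangular with positive diagonal. The law of $B_0B_0^*$ is unitarily invariant. So $B_0'$ has the law of $B_0$ and is independent of that column. The other columns of $A$, multiplied by $U$ and $V^*$, are still independent Gaussians. Repeat this with the first $n-2$ rows, and so on.

In the end $A$ is Hessenberg with $\theta b_k^2\sim\mathrm{Gamma}(k)$, and $P=\pm b_1\cdots b_{n-1}(X_1,\dots,X_n)$ with $X$ as in \eqref{srec}. The leading coefficient of $X_k$ is $\prod_{j<k}d_j/b_j$, so $|\mathcal R|=\prod b_k^kd_k^{n-k}$. Reweighting gives the stated parameters.
\end{proof}

\section{P\'olya's urn after the turning point}

At a point $z$, the recursion changes character at time $k=|z|^2$. After that time it behaves like an urn. In this section and the next the entries are general, and $D$ is the closed disk of fixed radius $L\ge1$ about a point $r\ge0$. Constants may depend on $L$ and on the moment bounds, but not on $r$.

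Let $T$ be large and $m=(r+T)^2$. For $k\ge m$ put $\Delta_k=k-r^2$ and
$$
a_k=\prod_{i=m}^{k-1}\Big(1+\frac1{\theta\Delta_i}\Big),\qquad
M_k(z,w)=\frac1{a_k}\Big(S_k+\frac{z\bar w}{k-z\bar w}R_k\Big).
$$

\begin{lemma}\label{l:urn}
(i) For $z,w\in D$ the sequence $M_k(z,w)$ converges almost surely, and
$$
\ev_m\sup_{k\ge m}|M_k(z,w)-M_m(z,w)|^2\le CT^{-2}M_m(z,z)M_m(w,w).
$$
In the Gaussian model $C$ is uniform over $\beta\ge\beta_0>0$. For $r=0$ the bound also holds for \eqref{srec} and $k\le n$, uniformly in $n$.

(ii) Let $T\to\infty$ and $(\sqrt n-r)/T\to\infty$. Multiply all the $X_k$ by a common $\F_m$-measurable analytic function without zeros, and suppose that $M_m(r+\cdot,r+\cdot)$ then converges in law to $K_*$. Then $\sqrt{\theta\Delta_n/a_n}\,X_{n+1}(r+\cdot)$ converges in law to the GAF with random kernel $K_*$.
\end{lemma}

\begin{proof}
(i) Condition on $\F_m$. By linearity we may assume $M_m(z,z)=M_m(w,w)=1$. We have $\Delta_k\ge T\sqrt k$ and $|z\bar w-r^2|\le C\sqrt k$, and
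$$\sum_{k\ge m}\sqrt k\,\Delta_k^{-2}\le C/T,\qquad \sum_{k\ge m}k\,\Delta_k^{-3}\le C/T^2.$$
Fix a finite time horizon. Let $B$ be the largest of the norms $\|M_k(z,z)\|_2$ and $\|M_k(w,w)\|_2$ up to that time. Put $\rho_k=(\|R_k(z,z)\|_2+\|R_k(w,w)\|_2)/a_k$. On the diagonal $S_k\ge R_k$, so $S_k\le a_kM_k$ and $\rho_m\le C\Delta_m/m$.

If $\ev[V|U]=0$ then $\|U+V\|_4^2\le\|U\|_4^2+C\|V\|_4^2$. Applied to \eqref{rec}, this gives $\rho_{k+1}\le(1-\frac{\Delta_k}{2k})\rho_k+CB/k$. By induction,
\begin{equation}\label{rho}
\rho_k\le CB\Big(\frac1{\Delta_k}+\frac{\Delta_m}m\Big(1-\frac{\Delta_m}{2m}\Big)^{k-m}\Big).
\end{equation}
Since $k/\Delta_k^2$ decreases, it follows that $\sum k\Delta_k^{-2}\rho_k\le CB/T^2$.

Next, we have
$$a_{k+1}M_{k+1}=S_k+\frac{k+1}{k+1-z\bar w}R_{k+1},\qquad \ev_kR_{k+1}=\ev b_k^{-2}\,(z\bar wR_k+S_k/\theta).$$
Substituting the second identity in the first gives
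\begin{equation}\label{drift}
a_{k+1}\,|\ev_kM_{k+1}-M_k|\le C\Delta_k^{-2}\big(k|R_k|+\sqrt k\,|S_k|\big).
\end{equation}
The $L^2$ norms of these drifts therefore sum to at most $CB/T$.

For the martingale part, $X_{k+1}-zX_k/\sqrt k$ has conditional $L^4$ norm at most $C\sqrt{S_k(z,z)/k}$. Hence
$$\|M_{k+1}-\ev_kM_{k+1}\|_2^2\le C\Delta_k^{-2}(k\rho_kB+B^2),$$
and these terms sum to at most $CB^2/T^2$. By Doob's inequality, $\|\sup|M_k-M_m|\|_2\le CB/T$. Taking both arguments equal shows $B\le1+CB/T$, so $B\le2$ for every horizon. The bound and the convergence follow.

For \eqref{srec} with $r=0$ we have $\Delta_k=k$ and $\|d_k\|_4\le C$. The new terms change $\ev_kR_{k+1}$ by $O(|R_k|/k+|S_k|/(kn))$, which \eqref{drift} allows. The fourth moment bounds still hold.

(ii) Keep the same normalization. By \eqref{rho}, $\rho_k\le C/\Delta_k$ once $\sqrt k\ge r+2T$. For these $k$, part (i) gives $S_k/a_k-M_m\to0$ in $L^2$, uniformly in $k$.

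We also have $\max_{j\le n}|X_j|^2/a_n\to0$ in probability. Indeed, the indices with $\Delta_j\ge\eps\Delta_n$ contribute at most $C/(\eps\Delta_n)$ to $\ev\sum|X_j|^4/a_n^2$. The remaining indices contribute at most $C\eps^{1/\theta}$ to $\ev S_n/a_n$.

Fix $J$ and iterate \eqref{rec} from $n'=n-Jn/\Delta_n$:
$$
X_{n+1}=X_{n'}\prod_{i=n'}^n\frac z{b_i}-\sum_{k=n'}^n\frac1{b_k}\Big(\prod_{i=k+1}^n\frac z{b_i}\Big)\sum_{j\le k}h_{kj}X_j.
$$
Since $n-n'=o(\sqrt n)$, we have $\sum_{i=n'}^n|\log(b_i/\sqrt n)|\to0$ in probability. Also $a_{n'}/a_n\to1$. The first term is of order $e^{-J/4}\sqrt{a_n/\Delta_n}$.

Given $b_{n'},\dots,b_n$, the second term is a martingale in the entries $h_{kj}$. It satisfies Lyapunov's condition by the bound on $\max|X_j|$, and its pseudo-covariance is zero. Summing a geometric series, its conditional covariance is
$$
\frac{a_n}{\theta\Delta_n}\big(M_m(z,w)+O(e^{-J/2})+o(1)\big).
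$$
Apply the martingale central limit theorem and let $J\to\infty$. This gives the finite-dimensional distributions. The bound $\rho_{n+1}\le C/\Delta_n$ holds throughout $D$, and gives tightness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Take $r=0$. Then $a_n/n^{1/\theta}\to\Gamma(m)/\Gamma(m+1/\theta)$. Integrating the bound in Lemma \ref{l:urn}(i) over $D^2$ and using analyticity, we get
$$n^{-1/\theta}S_n\to K\qquad\text{almost surely, locally uniformly.}$$
The same bound gives $P(K(z,z)=0)\le C/T^2$ for every large $T$. So $K(z,z)>0$ almost surely for each $z$. Note also that $n^{-1/\theta}R_n\to0$.

Given $\F_n$, the function $Q_n/(b_1\cdots b_{n-1})$ is complex Gaussian with mean $zX_n$ and covariance $S_n/\theta$. This proves the convergence, with $A_n=b_1\cdots b_{n-1}\,\theta^{-1/2}n^{1/(2\theta)}$.

For fixed $m$, the first $m$ terms of \eqref{srec} converge in law to those of \eqref{rec} as $n\to\infty$. Lemma \ref{l:urn}(i) controls the later terms uniformly in $n$. So $\tilde S_n/\tilde S_n(0,0)\Rightarrow K/K(0,0)$, and Lemma \ref{l:sphere} yields
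\begin{equation}\label{inv}
e^{-\bar az-a\bar w}\,\frac{K(z+a,w+a)}{K(a,a)}\ \stackrel d=\ \frac{K(z,w)}{K(0,0)}.
\end{equation}
Hence $\Z_\beta$ is translation invariant. Reflection invariance is clear. Rotation invariance holds because conjugating $e^{-i\alpha}H_n$ by $\mathrm{diag}(e^{ik\alpha})$ only changes the phases of the $h_{kj}$.

The first $m$ terms of \eqref{rec} are continuous in law in $\beta$. As $\beta\to\infty$ they tend to $X_{k+1}=z^k/\sqrt{k!}$. Since Lemma \ref{l:urn}(i) is uniform in $\beta\ge\beta_0$, the law of $K$ is continuous in $\beta$ and $K\to e^{z\bar w}$. The intensity is computed in Section \ref{s:clt}.
\end{proof}

\section{The recursion before the turning point}

Before the turning point, $X_k$ grows quickly and its logarithm is almost linear in the entries. We prove this uniformly over $D$ by working in the Hilbert space of analytic functions with norm
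$$\Big\|\sum c_j(z-r)^j\Big\|^2=\sum(1+j)^2L^{2j}|c_j|^2.$$
Here $\sup_D|f|\le C\|f\|$ and $\|fg\|\le C\|f\|\|g\|$. Multiplication by $z-r$ has norm at most $2L$. Vectors of functions carry the $\ell^2$ norm.

Let $T$ be large and $r\ge2T$, and now let $m=(r-T)^2$. For $k\le m$ put $\tau_k=r-\sqrt k$ and $\ell_k=r/\tau_k$. Multiplication by $\sqrt k/z$ has norm at most $1-1/(2\ell_k)$. We will use that
$$\sum_{k\le m}r^{-1}\tau_k^{-q}\le C_qT^{1-q}\qquad(q>1).$$
Define
$$
v_k=(X_j/X_k)_{j\le k},\qquad w_k=-\frac1z\sum_{j\le k}h_{kj}(v_k)_j .
$$
Then \eqref{rec} becomes
$$
X_{k+1}=\frac z{b_k}(1+w_k)X_k,\qquad v_{k+1}=\Big(\frac{b_k\,v_k}{z(1+w_k)},\,1\Big).
$$
The noiseless profile is given by $v_1^0=(1)$ and $v^0_{k+1}=(\sqrt k\,v^0_k/z,\,1)$. It satisfies $c\ell_k\le|v_k^0(r)|^2$ and $\|v_k^0\|^2\le C\ell_k$. Set
$$
w_k^0=-\frac1z\sum_{j\le k}h_{kj}(v^0_k)_j,\qquad f_k=\|v_k-v_k^0\|/\sqrt{\ell_k}.
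$$

\begin{lemma}\label{l:before}
Start the recursion at a time $m_1\le m$ from a given vector with last coordinate $1$ and $f_{m_1}\le\tau_{m_1}^{-1/2}$. For every $p$ there is an event $\Omega$ with $P(\Omega^c)\le C_pT^{-p}$ on which
$$
X_m=\Big(\prod_{k=m_1}^{m-1}\frac z{b_k}\Big)\exp\Big(\sum_{k=m_1}^{m-1}w_k^0+\mathcal E\Big),
$$
with $\ev[\|\mathcal E\|;\Omega]\le CT^{-1/2}$ and $\ev[f_m;\Omega]\le f_{m_1}+C/T$. Moreover,
\begin{equation}\label{flat}
\ev\Big\|\sum_{k=m_1}^{m-1}\big(w_k^0-w_k^0(r)\big)\Big\|^2\le CT^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $c>0$. In the recursion for $v_k$, replace $w_k$ by $\tilde w_k=w_k1(\|w_k\|\le c)$. Let $\sigma$ be the first time at which $f_k>1$. For $k<\sigma$ and even $p$ we have
$$\ev_k\|w_k\|^p\le C_p(\ell_k/r^2)^{p/2}=C_p(r\tau_k)^{-p/2}.$$
So the replacement matters before time $\sigma\wedge m$ with probability at most $C_pT^{2-p}$.

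Apart from a zero last coordinate,
$$
v_{k+1}-v^0_{k+1}=\frac{\sqrt k}z(v_k-v_k^0)+\epsilon_k,\qquad \epsilon_k=\frac1z\Big(\frac{b_k}{1+\tilde w_k}-\sqrt k\Big)v_k .
$$
We have $\|(1+\tilde w_k)^{-1}-1+w_k\|\le C\|w_k\|^2$ and $\ev_kw_k=0$. So for $k<\sigma$,
$$
\ev_k\|\epsilon_k\|^p\le C_p\tau_k^{-p},\qquad \|\ev_k\epsilon_k\|\le C\tau_k^{-1}\ell_k^{-1/2}.
$$
Expand the $p$th power of the norm to second order, and use $\ell_{k+1}\ge\ell_k\ge1$ and Young's inequality. This gives
\begin{align*}
\ev_kf_{k+1}^p&\le\Big(1-\frac1{2\ell_k}\Big)f_k^p+\frac{C_p}{\ell_k}\Big(\frac{f_k^{p-1}}{\tau_k}+\frac{f_k^{p-2}}{\tau_k^2}+\frac1{\tau_k^p}\Big)\\
&\le\Big(1-\frac1{4\ell_k}\Big)f_k^p+\frac{C_p}{\ell_k\tau_k^p}.
\end{align*}
By induction, $\ev[f_k^p;k\le\sigma]\le\max(f_{m_1}^p,C_p\tau_k^{-p})$. By optional stopping, $P(\sigma\le m)\le f_{m_1}^p+C_pT^{2-p}$. Let $\Omega$ be the event that $\sigma>m$ and no replacement occurs before time $m$. Since $p$ is arbitrary, $\Omega$ has the stated probability.

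On $\Omega$ we have $\mathcal E=\sum(w_k-w_k^0)-\frac12\sum w_k^2+O(\sum\|w_k\|^3)$. Stop all three sums at $\sigma$. The first is a martingale with second moment at most $C\sum r^{-1}\tau_k^{-2}\le C/T$. The second is a martingale because $\ev h_{kj}^2=0$, and its second moment is at most $C\sum(r\tau_k)^{-2}\le C/T^2$. The third has expectation at most $C\sum(r\tau_k)^{-3/2}\le C/T$.

Finally, $|v_k^0(z)/z|\le C\sqrt{\ell_k}/r$ for $|z-r|\le\tau_k/2$. Cauchy's estimates bound the $k$th term of \eqref{flat} by $C/(r\tau_k^3)$ in mean square. The terms are independent and centered.
\end{proof}

\section{Analysis of the edge and the bulk}

\begin{proof}[Proof of Theorem \ref{t:univ}]
Conjugating as in the proof of Theorem \ref{t:limit}, we may assume that $r=z_n$ is positive. In part (a), $r=\sqrt n$. Write $z=r+\zeta$. Take $T_1>T$, and set $m_1=(r-T_1)^2$ and $m=(r-T)^2$.

Let $X^\lambda$ solve \eqref{rec} from time $m_1$ on, with initial vector $v^0_{m_1}+\lambda(v_{m_1}-v^0_{m_1})$. Thus $X^1=X/X_{m_1}$, while $X^0$ feels no noise before time $m_1$.

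\medskip
{\bf Step 1: $X^0$ converges to the solution of \eqref{sde}.} Put $k=(r+t)^2$, so that one step takes time $dt=(1+o(1))/(2r)$. Multiply $X^0_k$ by $(z/r)^{m_1-r^2}$ and by a suitable constant. By Stirling's formula the initial data then converge to $e^{2\zeta t-t^2}$, $t\le-T_1$.

For bounded $t$, the increment $X_{k+1}-X_k$ has conditional mean $(\zeta-t+o(1))X_k/r$. Its conditional covariance is $(1+o(1))S_k/(\theta r^2)+O(R_k/r^2)$, and its pseudo-covariance is $O(r^{-2}|X_k(z)X_k(w)|)$. Its fourth moment is $O(r^{-2})$ as long as $X_k$ and $S_k/r$ stay bounded.

Evaluate $(X_k,\,S_k/2r)$ at finitely many points $\zeta$. By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, this process converges to $(F_t,\int_{-\infty}^tF_s\otimes\bar F_s\,ds)$ with $F=F^{T_1}$. The limiting martingale problem is well posed, since its covariance matrix increases from a positive definite one and its coefficients grow at most linearly.

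For bounded $t$ and $\zeta$, every solution of \eqref{rec} satisfies
\begin{equation}\label{gron}
\ev_k[R_{k+1}+S_{k+1}/r]\le(1+C/r)(R_k+S_k/r)
\end{equation}
on the diagonal. This gives tightness as analytic functions.

\medskip
{\bf Step 2: the noise before time $m_1$ is forgotten.} Apply Lemma \ref{l:before} and \eqref{flat} from time $1$ to $m_1$. With probability tending to $1$ as $T_1\to\infty$, uniformly in $r$, we have $f_{m_1}\le T_1^{-3/4}$ and
\begin{equation}\label{early}
X_{m_1}(z)/X_{m_1}(r)=(z/r)^{m_1-1}(1+o(1))\quad\text{on }D.
\end{equation}

Now apply the lemma from $m_1$ to $m$, once with $\lambda=0$ and once with $\lambda=T_1^{1/5}$. The sum $\sum w_k^0$ is the same in both cases. So, outside an event whose probability is small for large $T$, both values of $\lambda$ give
$$\|X^\lambda_m/X_m^0\|\le C,\qquad \|(X_j^\lambda/X^0_m)_{j\le m}\|\le C\sqrt{\ell_m}.$$
But $X^\lambda$ is affine in $\lambda$. The same two bounds therefore hold for $X^1-X^0$, with an extra factor $CT_1^{-1/5}$.

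Normalize both solutions by the factor $(z/r)^{m_1-r^2}/X^0_m(r)$. By the lemma and \eqref{flat}, outside an event of the same kind, $X_m^0$ is then bounded on $D$ by a constant that does not depend on $T_1$. By \eqref{gron}, $X^1-X^0$ and its kernel divided by $r$ tend to zero in probability at any fixed $t\ge-T$. Here $T$ is fixed, $r\to\infty$, and then $T_1\to\infty$.

\medskip
{\bf Step 3: the edge.} We must divide by $X^0_{n+1}(r)$. In our normalization it converges to $F_0^{T_1}(0)/F^{T_1}_{-T}(0)$. Up to a deterministic factor, this is a planar Brownian motion started at $1$ and run for a random time. On the event of Step 2 that time is tight, uniformly in $T_1$. So the divisor is bounded away from zero in probability.

Let $T\to\infty$ last. By \eqref{early} and Step 2, the function in (a) differs from its analogue for $X^0$ by an amount that tends to zero in probability as $r\to\infty$ and then $T_1\to\infty$. By Step 1 that analogue converges to $F_0^{T_1}/F_0^{T_1}(0)$. These laws therefore form a Cauchy family as $T_1\to\infty$. Their limit $F$ exists, and (a) follows.

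\medskip
{\bf Step 4: the bulk.} Fix a large $T'$, and let $M=M_{(r+T')^2}$ be the kernel of Lemma \ref{l:urn} at its initial time. Put
$$\hat M=(r/z)^{r^2}(r/\bar w)^{r^2}M(z,w)/M(r,r).$$
Since $M(r,r)\ge S_m(r,r)$, Steps 1 and 2 apply to $\hat M$ as in Step 3. They show that $\hat M$ has a limit law as $r\to\infty$, which depends only on $\beta$ and $T'$.

We identify it using the Gaussian model. There Lemma \ref{l:urn}(i) shows that $\hat M$ is within $O(1/T')$, in relative terms, of $K$ normalized in the same way. By \eqref{inv}, the latter converges in law as $r\to\infty$ to
$$K_*(\zeta,\zeta')=e^{\zeta^2/2+\bar\zeta'^2/2}K(\zeta,\zeta')/K(0,0).$$
So for general entries $\hat M\Rightarrow K_*$, if $T'\to\infty$ slowly enough. Now apply Lemma \ref{l:urn}(ii). The zeros of the GAF with kernel $K_*$ have the law of $\Z_\beta$, which proves (b).
\end{proof}

\section{Fluctuations of the random covariance kernel}\label{s:clt}

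We return to Gaussian entries. Fix $z$ and put $x=|z|^2$. Abbreviate $S_k=S_k(z,z)$, and set $y_k=|X_k(z)|^2/S_k$ and $\mu_k=\theta xy_k$. Given $\F_k$, we have
\begin{equation}\label{chain}
\eta_k:=\frac{S_{k+1}}{S_k}-1\stackrel d=\frac{G_{1+N}}{Y},\qquad y_{k+1}=\frac{\eta_k}{1+\eta_k}.
\end{equation}
Here $N\sim\mathrm{Poisson}(\mu_k)$, $G_a\sim\mathrm{Gamma}(a)$ and $Y\sim\mathrm{Gamma}(\theta k)$ are independent. This is the Poisson mixture form of the noncentral $\chi^2$ law. In particular, $y_k$ is a Markov chain. For a fixed final time $n$, define
$$
V_k(y)=\ev[\log(S_n/S_k)\,|\,y_k=y],\qquad U_k(\eta)=\log(1+\eta)+V_{k+1}\Big(\frac\eta{1+\eta}\Big).
$$

\begin{lemma}\label{l:value}
We have $0\le V_k'(y)\le1/y$. If $k>x$, then also $V_k'\le x/(k-x)$ and $0\le U_k'\le k/(k-x)$.
\end{lemma}

\begin{proof}
Differentiate the Poisson weights in $V_k(y)=\ev U_k(G_{1+N}/Y)$, and use the identity $\ev g(G_{a+1})-\ev g(G_a)=\ev g'(G_{a+1})$. We get
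$$
V_k'(y)=\theta x\,\ev\big[U_k'(G_{2+N}/Y)/Y\big],\qquad U_k'(\eta)=\frac1{1+\eta}+\frac{V_{k+1}'}{(1+\eta)^2}.
$$
Argue by backward induction from $V_n=0$. If $0\le V'_{k+1}\le1/y$, then $0\le U_k'\le1/\eta$. So $0\le V_k'\le\theta x\,\ev\frac1{1+N}\le1/y$.

If $V'_{k+1}\le x/(k+1-x)$, then $U_k'\le\frac k{k-x}\frac1{1+\eta}$. So
$$V_k'\le\frac k{k-x}\,\theta x\,\ev\frac1{Y+G_{2+N}}\le\frac x{k-x}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clt} and of the intensity in Theorem \ref{t:limit}]
We start from
$$\sum\varphi(z/R)=\frac1{4\pi}\int\Delta\varphi(u)\log|Q(Ru)|^2\,d^2u.$$
Let $T=R^{1/10}$ and $|z|\le CR$. Put $m'=(|z|+T)^2$. Put $m=(|z|-T)^2$ if $|z|\ge2T$, and $m=1$ otherwise. We split the martingale
$$\mathcal V_k=\ev_k\log S_n=\log S_k+V_k(y_k)$$
at the times $m$ and $m'$. All bounds will be uniform in $n$. By \eqref{chain}, $\log(1+\eta_k)$ and $\log y_k$ have $L^2$ norm $O(\log R)$ for $k\le m'$.

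\medskip
{\bf After time $m'$.} By \eqref{chain}, $\ev\mu_{k+1}\le\frac xk(1+\ev\mu_k)$. Iterate this from time $(|z|+T/2)^2$, starting with $\mu_k\le\theta x$. We obtain
\begin{equation}\label{mu}
\ev\mu_k\le C(1+|z|/T)\qquad(k\ge m').
\end{equation}
The conditional variance of $\eta_k$ is at most $C(1+\mu_k)/k^2$. So Lemma \ref{l:value} gives
$$
\ev(\mathcal V_n-\mathcal V_{m'})^2\le C\sum_{k\ge m'}\frac{1+|z|/T}{(k-x)^2}\le CT^{-2}.
$$

\medskip
{\bf Between $m$ and $m'$.} The difference $\mathcal V_{m'}-\mathcal V_m$ is the conditionally centered version of $\log(S_{m'}/S_m)+V_{m'}(y_{m'})$. By Lemma \ref{l:value}, $V_{m'}$ has oscillation $O(\log R)$.

If $|z|\ge2T$, then in each of the $O(T|z|)$ steps the conditional mean of $S_k+|z||X_k|^2$ grows by a factor of at most $1+CT/|z|$. Hence $\ev_m[S_{m'}/S_m]\le CRe^{CT^2}$. If $|z|<2T$, there are only $O(T^2)$ steps. In both cases $\ev(\mathcal V_{m'}-\mathcal V_m)^2\le CT^5$.

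For two points $z$, these martingale increments are orthogonal unless the intervals $[m,m']$ overlap. That happens for a fraction $O(T/R)$ of pairs. So the integral of $\mathcal V_{m'}-\mathcal V_m$ against $\Delta\varphi$ has second moment $O(T^6/R)$, which tends to zero.

\medskip
{\bf Before time $m$.} For $|z|\ge2T$, write
$$\mathcal V_m=\log|X_m|^2+\big(V_m(y_m)-\log y_m\big).$$
By Lemma \ref{l:value}, the bracket is a $1$-Lipschitz function of $\log y_m=-\log|v_m|^2$. Apply Lemma \ref{l:before} with $m_1=1$, after a rotation. On $\Omega$, $\log y_m$ is within $O(f_m\log R)$ of a constant. Off $\Omega$ we use the polynomial $L^2$ bounds above, with $p$ large. We find that $\mathcal V_m-\ev\mathcal V_m-\Lambda(z)\to0$ in $L^1$, uniformly in $z$, where
$$
\Lambda(z)=2\Re\sum_{k<m}w_k^0(z)-\sum_{k<m}(\log b_k^2-\ev\log b_k^2).
$$
This is trivially true when $m=1$.

\medskip
{\bf The mean.} These bounds show that the variance of $\log S_n$ is bounded in $n$. Since $\log S_n-\theta^{-1}\log n$ converges almost surely to $\log K(z,z)$, it also converges in $L^1$. Set $z=w=-a$ in \eqref{inv}, take expected logarithms, and use rotation invariance. This gives
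$$\ev\log K(a,a)=|a|^2+\ev\log K(0,0).$$
Given $K$, the variable $|Q(z)|^2/K(z,z)$ is standard exponential. So the intensity is $1/\pi$. We have also shown that the centered integral of $\log K(Ru,Ru)$ against $\Delta\varphi$ differs from that of $\Lambda(Ru)$ by $o(1)$ in $L^1$.

\medskip
{\bf The Gaussian term.} From the definition of $w_k^0$,
$$
\ev\,w_k^0(z)\overline{w_k^0(z')}=\frac1{\theta z\bar z'}\sum_{i\ge0}\frac{(k-1)\cdots(k-i)}{(z\bar z')^i}.
$$
Also $\mathrm{Var}(\log b_k^2)=1/(\theta k)+O(k^{-2})$. So for $0<|u|<|u'|$, the quantity $\theta\,\mathrm{Cov}(\Lambda(Ru),\Lambda(Ru'))-\log R^2$ converges, up to an additive constant, to
$$
2\Re\int_0^{|u|^2}\frac{ds}{u\bar u'-s}+\log|u|^2=\log\frac{|u|^2|u'|^2}{|u-u'|^2}.
$$
The convergence is dominated by $C(1+|\log|u||+|\log|u'||+|\log(|u'|-|u|)|)$. Terms that depend on one variable vanish against $\Delta\varphi$. The variance of $\frac1{4\pi}\int\Delta\varphi(u)\Lambda(Ru)\,d^2u$ therefore tends to
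$$
\frac1{16\pi^2\theta}\iint\Delta\varphi(u)\Delta\varphi(u')\log\frac1{|u-u'|^2}=\frac{\|\nabla\varphi\|^2}{2\pi\beta}.
$$
The part coming from the $h_{kj}$ is Gaussian. The independent part coming from the $b_k$ is a sum of $O(R^2)$ independent terms. Because $\int\Delta\varphi=0$, their coefficients are $O((k+T^2)/R^2)$. So this part is asymptotically Gaussian, by Lyapunov's theorem.

\medskip
{\bf From $K$ to $Q$.} Let $c(z,z')=|K(z,z')|^2/(K(z,z)K(z',z'))$. Given $K$, the field $\log(|Q|^2/K)$ has constant mean and covariance $\sum_{j\ge1}c^j/j^2\le2c$; see \cite[Section 3.5]{HKPV}. By \eqref{inv}, it remains to show that $c(z,0)\to0$ in probability as $z\to\infty$.

Take $R=|z|$. Define $c_k$ from the kernel $S_k$ at the points $z$ and $0$ in the same way, and put $\Phi_k=-\log(1-c_k)$. Let $\mathbf S_k$ be the $2\times2$ matrix of $S_k$ at these points. Given $\F_k$,
$$\det\mathbf S_{k+1}/\det\mathbf S_k-1\ \stackrel d=\ G_{2+N'}/Y,$$
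where $N'$ is Poisson with mean $\mu_k/(1-c_k)\ge\mu_k$. With $\Psi$ the digamma function, $\ev\log(1+G_a/Y)=\Psi(\theta k+a)-\Psi(\theta k)$. Comparing with \eqref{chain} at $z$ and at $0$, we get
$$
\ev_k\Phi_{k+1}-\Phi_k\le\frac1{\theta k}-\ev\frac1{\theta k+1+N}\le\frac{1+\mu_k}{(\theta k)^2}.
$$
Use $\mu_k\le\theta x$ for $k<m'$ and \eqref{mu} afterwards. The expectations of these bounds, summed over $k\ge m$, are $O(T/|z|)$. So it suffices to show that $c_m\to0$ in probability.

With $j=m-|z|$, the Cauchy--Schwarz inequality gives
$$
\sqrt{c_m}\le\Big(\frac{S_j(z,z)}{S_m(z,z)}\Big)^{1/2}+\Big(1-\frac{S_j(0,0)}{S_m(0,0)}\Big)^{1/2}.
$$
The first term tends to zero by Lemma \ref{l:before}, since $v_m^0$ is concentrated on its last $O(|z|/T)$ coordinates. The second tends to zero because $k^{-1/\theta}S_k(0,0)$ has a positive limit.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABZ} F. Augeri, R. Butez, O. Zeitouni. A CLT for the characteristic polynomial of random Jacobi matrices, and the G$\beta$E. \emph{Probab. Theory Related Fields}, 2023.
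\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.}, 2019.
\bibitem{BL} J. Boursier, T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.
\bibitem{Ch} D. Cheliotis. Triangular random matrices and biorthogonal ensembles. \emph{Statist. Probab. Lett.}, 2018.
\bibitem{DY} S. Dubova, K. Yang. Bulk universality for complex non-Hermitian random matrices. Preprint, 2024.
\bibitem{DE} I. Dumitriu, A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.}, 2002.
\bibitem{ES} A. Edelman, B. Sutton. From random matrices to stochastic operators. \emph{J. Stat. Phys.}, 2007.
\bibitem{EK} S. Ethier, T. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.
\bibitem{GP} S. Ghosh, Y. Peres. Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. \emph{Duke Math. J.}, 2017.
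\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, B. Vir\'ag. \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}. AMS, 2009.
\bibitem{KK} R. Killip, R. Kozhan. Matrix models and eigenvalue statistics for truncations of classical ensembles of random unitary matrices. \emph{Comm. Math. Phys.}, 2017.
\bibitem{Kr} M. Krishnapur. From random matrices to random analytic functions. \emph{Ann. Probab.}, 2009.
\bibitem{KV} M. Krishnapur, B. Vir\'ag. The Ginibre ensemble and Gaussian analytic functions. arXiv:1112.2457.
\bibitem{LP} G. Lambert, E. Paquette. Strong approximation of Gaussian $\beta$-ensemble characteristic polynomials: the hyperbolic regime. \emph{Ann. Appl. Probab.}, 2023.
\bibitem{LS} T. Lebl\'e, S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.}, 2018.
\bibitem{MO} A. Maltsev, M. Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. \emph{Probab. Theory Related Fields}, 2024.
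\bibitem{MT} F. Mezzadri, H. Taylor. A matrix model of a non-Hermitian $\beta$-ensemble. Preprint, 2023.
\bibitem{RRV} J. Ram\'irez, B. Rider, B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.}, 2011.
\bibitem{RV} B. Rider, B. Vir\'ag. Complex determinantal processes and $H^1$ noise. \emph{Electron. J. Probab.}, 2007.
\bibitem{ST} M. Sodin, B. Tsirelson. Random complex zeroes, I. Asymptotic normality. \emph{Israel J. Math.}, 2004.
\bibitem{VV} B. Valk\'o, B. Vir\'ag. Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.}, 2009.
\end{thebibliography}

\end{document}
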